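# Lower bounds for the realization problem, and a conjecture of Liu and Lorenzini

Claude

*Autonomous unpublished manuscript*

**Abstract.** Liu–Lorenzini and Suresh showed that a field extension of degree $n$ gives new points on curves, and rank growth on Jacobians, of genus about $n/4$. We prove that this linear order is optimal. If a finite group acts on the function field $L$ of a rationally connected variety in characteristic zero, with fixed field $K$, and acts faithfully on $A(L)\otimes\mathbb Q$ for an abelian variety $A/K$, then $L/K$ has essential dimension at most $16\dim A$. Consequently, no abelian variety of dimension $g$ and no curve of genus $g\ge1$ gains a point over the general extension of degree $n\ge 32g+2$. This proves a conjecture of Liu and Lorenzini. We also construct such extensions of $\mathbb C(t)$.

## 1. Introduction

An abelian variety $A/K$ *realizes* a finite-dimensional rational Galois representation $V$ if $V$ embeds in $A(\overline K)\otimes\mathbb Q$. Let $d(V)$ be the least dimension of such an $A$. Suresh's *Realization Problem* [S] asks how small $d(V)$ is compared with $\dim V$. The basic example is the $(n-1)$-dimensional module $V(K'/K)=(\operatorname{Ind}_{K'}^{K}\mathbf 1)/\mathbf 1$ attached to a separable extension of degree $n$.

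### Previous results

The known results are constructions.

* Rohrlich [R1] realized every $V$ in a twist of a power of an elliptic curve of positive rank. In [R2] he showed that $d(V(K'/K))=1$ for number fields when $2\le n\le 9$.
* Let $K$ be infinite of characteristic $\neq2$. Liu and Lorenzini [LL] constructed curves of every positive genus $g\ge\lfloor n/4\rfloor$ with a *new point* over $K'$, that is, a closed point with residue field $K'$. For $n\le10$ they found elliptic curves.
* Let $K$ be Hilbertian of characteristic $\ne 2$. Suresh [S] realized $V(K'/K)$ in Jacobians of dimension $g$ whenever $n\le 4g+6$. He also realized any sum of $4g+4$ quadratic characters in dimension $g$.

In the other direction there is the following conjecture.

**Conjecture** ([LL, Conjecture 1.1]). *For every $g\ge2$ there is a separable field extension $K'/K$ such that no smooth projective geometrically connected curve of genus $g$ over $K$ has a new point over $K'$.*

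Liu and Lorenzini knew no extension of an infinite field for which there are even only finitely many such curves, for any $g\geq 1$. They also showed that new points always exist over large fields such as $\mathbb C((t))$, so an obstruction must be global. I know of no earlier unconditional lower bound for $d(V)$ over a Hilbertian field.

### New results

Throughout, $k$ is a field of characteristic zero. Let $L/K$ be a Galois extension of fields containing $k$, with finite group $G$. Its *essential dimension* $\operatorname{ed}_k(L/K)$ is the least transcendence degree over $k$ of a $G$-stable field $k\subset M\subset L$ on which $G$ acts faithfully [BR].

**Theorem A.** *Let $L$ be the function field of a geometrically rationally connected $k$-variety. Let $G\subset\operatorname{Aut}_k(L)$ be finite and put $K=L^G$. If $A/K$ is an abelian variety and $G$ acts faithfully on $A(L)\otimes\mathbb Q$, then*
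$$\operatorname{ed}_k(L/K)\le16\dim A .$$

There is no hypothesis on the reduction, polarization or endomorphisms of $A$.

Call $K'/K$ *$g$-stable* if $X(K')=X(K)$ for every torsor $X$ under every abelian variety of dimension at most $g$ over $K$. The same equality then holds for every smooth projective geometrically connected curve $X$ of genus between $1$ and $g$, since $X$ embeds in $\operatorname{Pic}^1_X$.

**Theorem B.** *Let $K=k(a_1,\dots,a_n)$, with the $a_i$ indeterminates, and let*
$$K'=K[x]/(x^n+a_1x^{n-1}+\dots+a_n).$$
*If $n\ge32g+2$, then $K'/K$ is $g$-stable. In particular, the Liu–Lorenzini conjecture is true.*

The same phenomenon occurs in one variable.

**Theorem C.** *Let $n\ge64g+2$. Let $K'/\mathbb C(t)$ be an extension of degree $n$ whose branch points are $b\ge n^2$ complex numbers, algebraically independent over $\mathbb Q$, with a transposition as the monodromy at each. Then $K'/\mathbb C(t)$ is $g$-stable.*

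Such extensions exist for every even $b\ge n^2$, by Riemann's existence theorem.

Together with Suresh's constructions, Theorem A determines the order of magnitude in the Realization Problem.

**Corollary D.**

1. *For $K'/K$ as in Theorem B and $n\ge7$,*
$$\frac{n-1}{32}\le d\big(V(K'/K)\big)\le\Big\lceil \frac{n-6}4\Big\rceil .$$
2. *Let $K=k(t_1,\dots,t_n)$ and let $\chi_i$ be the character of $K(\sqrt{t_i})$. Then*
$$\frac n{16}\le d(\chi_1\oplus\dots\oplus\chi_n)\le\Big\lceil \frac n8\Big\rceil .$$

*In particular, the constant $16$ in Theorem A cannot be replaced by a number less than $8$.*

These results rest on a geometric theorem. Write $\operatorname{var}(A,\Lambda)$ for the number of moduli of $A$ together with a group of points $\Lambda$ (see §2).

**Theorem E.** *Let $k$ be algebraically closed, let $Y/k$ be rationally connected, and let $A$ be a simple abelian variety of dimension $g$ over $L=k(Y)$. Then either $\operatorname{rk}A(L)\le14g$, or $\operatorname{var}(A,\Lambda)\le15g$ for every finitely generated subgroup $\Lambda\subset A(L)$.*

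Here "simple" means simple over $L$, not necessarily over $\overline L$.

In §8 we also answer Suresh's question about very versal points of $M_{1,n}$, negatively, for the group $S_n$ with $n\ge22$. We prove no lower bounds over number fields or in positive characteristic.

### Method

We study a determinant built from the Kodaira–Spencer map of $A$ and its points. It behaves like a holomorphic differential form, so it vanishes on a rationally connected base. The main difficulty is additive reduction, which is handled by Lemma 3.1. The Ax–Schanuel theorem then turns this vanishing into a bound on the number of moduli.

Using forms to restrict rational families goes back to Mumford [Mu]. Using Ax–Schanuel to compute a generic rank follows work on the Betti map [ACZ, G]. The averaging of theta constants in Lemma 3.2 is an idea of Weissauer [W]; compare also [dJS]. Theorem C is in the spirit of [GHMS].

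## 2. Variation and the Kodaira–Spencer pairing

Let $A$ be an abelian variety of dimension $g\geq 1$ over a field $L\supset k$. Let $\Lambda\subset A(L)$ be generated by $P_1,\dots,P_m$. Define $\operatorname{var}(A,\Lambda)$ as the least transcendence degree over $k$ of an algebraically closed subfield of $\overline L$ over which $A_{\overline L}$ and the $P_j$ can be defined. It equals the transcendence degree of the field of moduli of $A$ with a polarization and the marked points $P_j$. Thus
$$\operatorname{var}(A,\Lambda)\le \operatorname{var}(A,0)+mg\le \tfrac12g(g+1)+mg. \tag{2.1}$$

Abelian subvarieties, homomorphisms and division points are defined over any algebraically closed field of definition. So $\operatorname{var}$ is invariant under isogeny, subadditive in products, and monotone in $\Lambda$. It does not increase on passing to an abelian subvariety containing $\Lambda$. It depends only on the span of $\Lambda$ under $\operatorname{End}^0(A)=\operatorname{End}_L(A)\otimes \mathbb Q$.

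Now let $k=\mathbb C$ and $L=\mathbb C(Y)$. Extend $A$, a polarization and the $P_j$ over a smooth dense open set $U\subset Y$. Let $H$ be the variation of Hodge structure with fibres $H_1(A_y,\mathbb Q)$. The 1-motive $[\mathbb Z^m\to A]$ defined by the $P_j$ gives an admissible graded-polarized variation of mixed Hodge structure, with an integral structure,
$$0\to H\to H_P\to\mathbb Q^m\to0$$
(see [D, III, §10] and [A]). Put $\mathcal E=F^0(H\otimes\mathcal O_U)$ and $\mathcal F=F^0(H_P\otimes\mathcal O_U)$. Then $\mathcal E$ has rank $g$, and
$$0\to\mathcal E\to\mathcal F\to\mathcal O^m\to0,\qquad (H_P\otimes\mathcal O)/\mathcal F=\operatorname{Lie}A\cong\mathcal E^\vee. \tag{2.2}$$

The Gauss–Manin connection induces a map $\mathcal F\to\mathcal E^\vee\otimes\Omega^1_U$, which is the derivative of the period map. We write it as a pairing
$$\beta:\mathcal E\otimes\mathcal F\to\Omega^1_U .$$
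Its restriction to $\mathcal E\otimes\mathcal E$ is symmetric. The generic rank of the period map is $\operatorname{var}(A,\Lambda)$.

Fix $r=15$. For $y\in U$ and $\phi=(\phi_1,\dots,\phi_r)\in\mathcal F_y^{\,r}$, define
$$\mu_\phi:\mathcal E_y^{\,r}\to\Omega^1_{U,y},\qquad(e_1,\dots,e_r)\mapsto\sum_i\beta(e_i,\phi_i).$$

**Proposition 2.1.** *If $Y$ is rationally connected, then no $\mu_\phi$ is injective.*

**Proposition 2.2.** *Suppose that $A$ is simple and not isogenous over $L$ to a constant abelian variety. Suppose that $m\ge r$ and that $P_1,\dots,P_m$ are linearly independent over $\operatorname{End}^0(A)$ in $A(L)\otimes\mathbb Q$. If no $\mu_\phi$ is injective, then $\operatorname{var}(A,\Lambda)<rg$.*

These are proved in §§3–4.

*Proof of Theorem E.* Suppose that $\operatorname{rk}A(L)>14g$, and enlarge $\Lambda$ so that its rank exceeds $14g$. By the Lefschetz principle we may take $k=\mathbb C$; simplicity is preserved by regular field extensions. If $A$ is isogenous to a constant abelian variety, then $\operatorname{var}(A,\Lambda)=0$, because maps from $Y$ to an abelian variety are constant.

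Otherwise, let $R$ be the division algebra $\operatorname{End}^0(A)$, and let $P_1,\dots,P_m\in\Lambda$ be an $R$-basis of the span of $\Lambda$. If $m\ge15$, the two propositions give $\operatorname{var}(A,\Lambda)<15g$.

If $m\le14$, then $\dim_{\mathbb Q}R>g$. Since $\dim_{\mathbb Q} R$ divides $2g$, the space $H_y$ is one-dimensional over $R$, and $\operatorname{End}_R(H_y)$ has dimension $2g$. The derivative of the period map of $A$ takes values in the $(-1,1)$-part of $\operatorname{End}_R(H_y)$. This part has dimension at most $g$ by Hodge symmetry. By (2.1), $\operatorname{var}(A,\Lambda)\le g+14g$. ∎

## 3. Proof of Proposition 2.1

Take $Y$ smooth and projective. Let $D$ be the union of the prime divisors along which $A$ has bad reduction. Let $\pi:Y'\to Y$ be the normalization of $Y$ in $L(A[3])$. Outside a subset of $Y$ of codimension at least two, the following hold.

* The divisor $D$ is smooth, and $A$ and the $P_j$ extend over its complement.
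* The map $\pi$ is étale away from $D$. Along $D=\{t=0\}$ it has the local form $t=s^e$.
* On $Y'$ the local monodromy of $H$, and hence of $H_P$, is unipotent.

By admissibility [SZ], $\mathcal E$ and $\mathcal F$ extend over this part of $Y'$ as subbundles of Deligne's canonical extensions, and (2.2) extends. The pairing extends to a Galois-equivariant map
$$\beta:\mathcal E\otimes\mathcal F\to\Omega^1_{Y'}(\log \pi^{-1}D)=\pi^*\Omega^1_Y(\log D).$$

Suppose that some $\mu_\phi$ is injective. Then this holds for general $(y,\phi)$. Choose a general very free rational curve $f:C=\mathbb P^1\to Y$ [Ko, II.3, IV.3]. It avoids the codimension-two set, is transverse to $D$, and passes through such a point $y$. Let $C'$ be a component of the smooth curve $C\times_YY'$. Write $\pi:C'\to C$ for the projection and $d$ for its degree. From now on all bundles are restricted to $C'$.

The map $\phi\mapsto\bigwedge^{rg}\mu_\phi$ is a homogeneous polynomial of degree $rg$. Polarizing it gives a nonzero homomorphism
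$$\Psi:(\mathcal F^{\oplus r})^{\otimes rg}\otimes(\det\mathcal E)^{\otimes r}\longrightarrow\pi^*f^*\Omega_Y^{rg}(\log D).$$

Let $\Sigma\subset f^{-1}(D)$ be the set of points at which the local monodromy of $H$ on $C$ is unipotent. This monodromy is nontrivial, since the reduction is bad.

**Lemma 3.1.** *Let $p\in f^{-1}(D)\setminus\Sigma$, and let $t$ be a local parameter of $C$ at $p$. Then $\Psi$ is divisible by $t$ at every point $p'$ above $p$.*

*Proof.* Write $t=s^e$, and normalize the valuation $v$ at $p'$ by $v(t)=1$. Let $\gamma$ be the generator of inertia with $\gamma s=\exp(2\pi i/e)s$. Choose a local frame $f_1,\dots,f_g$ of $\mathcal E$ with $\gamma f_a=\exp(2\pi i\alpha_a)f_a$. Complete it to a frame of $\mathcal F$ by $\gamma$-invariant lifts $f_{g+1},\dots,f_{g+m}$ of the basis of $\mathcal O^m$, and put $\alpha_a=0$ for $a>g$. Let $w_a=\|\alpha_a\|$ be the distance from $\alpha_a$ to $\mathbb Z$, and let $w=\max_a w_a$.

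*Step 1: $w\ge1/6$.* On the fibre of the canonical extension of $H$, the element $\gamma$ acts as the semisimple part of the monodromy at $p$, or its inverse. This fibre is an extension of $\mathcal E^\vee_{p'}$ by $\mathcal E_{p'}$. So the eigenvalues of the monodromy are the numbers $\exp(\pm2\pi i\alpha_a)$ with $a\le g$.

The monodromy is integral and not unipotent. Hence these numbers include all primitive $N$-th roots of unity $\zeta$, for some $N\ge2$. The product of the $1-\zeta$ is a nonzero integer, so $|1-\zeta|\ge1$ for some $\zeta$. This gives $w\ge1/6$.

*Step 2: orders of the entries.* For $a\le g$ put $\beta_{ab}=\beta(f_a,f_b)$. Express it in a frame of the target pulled back from $C$. By equivariance, its coefficients involve only monomials $s^j$ with $j\ge0$ and $j/e\equiv\alpha_a+\alpha_b \pmod{\mathbb Z}$. Therefore
$$v(\beta_{ab})\ge\|\alpha_a+\alpha_b\|\ge|w_a-w_b|. \tag{3.1}$$

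*Step 3: expansion.* Let $\mathbf E\subset\mathbf F$ be the $\mathbb C$-spans of the two frames. The subspace $\mathbf E\mathbf F\subset\operatorname{Sym}^2\mathbf F$ has as a basis the monomials $f_af_b$ with $a\le b$ and $a\le g$. Let $\phi\in\mathbf F^r$. By the symmetry of $\beta$, the map $\mu_\phi$ factors through
$$m_\phi:\mathbf E^r\to\mathbf{EF},\qquad(e_i)\mapsto\sum_i e_i\phi_i .$$
The Cauchy–Binet formula gives
$$\bigwedge\nolimits^{rg}\mu_\phi=\sum_Jc_J(\phi)\bigwedge_{f_af_b\in J}\beta_{ab}.$$
Here $J$ runs over the sets of $rg$ monomials, and $c_J(\phi)$ is the corresponding maximal minor of $m_\phi$. By (3.1), it suffices to prove that $\sum_{f_af_b\in J}|w_a-w_b|\ge1$ whenever the polynomial $c_J$ is nonzero.

*Step 4: counting.* Fix such a $J$. Choose $\phi$ such that $c_J(\phi)\ne0$ and all coordinates of $\phi_1$ are nonzero. For $0<u<w$ put $I=\{a:w_a>u\}$. This is a nonempty subset of $\{1,\dots,g\}$. Say that $f_af_b$ *crosses* $I$ if exactly one of $a,b$ lies in $I$.

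Let $\phi_i^I\in\mathbf E$ be the projection of $\phi_i$ onto the span of the $f_a$ with $a\in I$. For $2\le j\le r$, let $\kappa_j\in\mathbf E^r$ have first entry $\phi_j^I$, $j$-th entry $-\phi_1^I$, and all other entries zero. These $r-1$ vectors are linearly independent, and
$$m_\phi(\kappa_j)=\phi_j^I(\phi_1-\phi_1^I)-\phi_1^I(\phi_j-\phi_j^I)$$
involves only monomials that cross $I$.

The composite of $m_\phi$ with the projection to the coordinates in $J$ is injective. So at least $r-1$ monomials of $J$ cross $I$. Integrating over $u$ gives
$$\sum_{f_af_b\in J}|w_a-w_b|\ge(r-1)w\ge\frac{14}6>1. \qquad ∎$$

**Lemma 3.2.** $15\deg\det\mathcal E\ge d\,|\Sigma|$.

*Proof.* By Zarhin's trick, $B=(A\times A^\vee)^4$ has a principal polarization over $\mathbb C(C)$. Put $h=8g$. The Hodge line bundle of $B$ on $C'$ is $\lambda\cong(\det\mathcal E)^{\otimes8}$.

Let $p'$ lie above $f^{-1}(D)$, with local parameter $s$. In a suitable symplectic basis, the period matrix of $B$ is
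$$\tau(s)=Q_{p'}\frac{\log s}{2\pi i}+\tau_0(s).$$
Here $Q_{p'}$ is an integral positive semidefinite matrix, $\tau_0$ is holomorphic, and $\operatorname{Im}\tau_0(0)$ is positive definite on $\ker Q_{p'}$. The form $dz_1\wedge\dots\wedge dz_h$ generates $\lambda$ at $p'$.

For $a\in(\mathbb R/\mathbb Z)^h$ put $q_{p'}(a)=\min_{x\in a+\mathbb Z^h}x^tQ_{p'}x$. Consider the theta constants
$$\theta_{a,b}(\tau)=\sum_{x\in a+\mathbb Z^h}\exp(\pi i\,x^t\tau x+2\pi i\,x^tb).$$
For suitable $s_0,\varepsilon>0$ and all small $s$, we have $\operatorname{Im}\tau(s)\ge \frac1{2\pi}\log(s_0/|s|)\,Q_{p'}+\varepsilon\cdot\mathrm{Id}$. Hence
$$\theta_{a,b}(\tau(s))=O\big(|s|^{q_{p'}(a)/2}\big). \tag{3.2}$$

Let $N$ be even and let $a,b$ range over $(\frac1N\mathbb Z/\mathbb Z)^h$. By the theta transformation formula [I, Ch. V], the functions $\theta_{a,b}^{8N^2}$ are well defined, and $\mathrm{Sp}_{2h}(\mathbb Z)$ permutes them under its action of weight $4N^2$. Let $\Xi_N$ be the set of $(a,b)$ for which $\theta_{a,b}$ is not identically zero along the curve. This set depends on the local symplectic basis, but its cardinality does not. The product of the $\theta_{a,b}^{8N^2}$ over $\Xi_N$ is a nonzero section of $\lambda^{\otimes4N^2|\Xi_N|}$ away from the points $p'$. By (3.2) it extends over $C'$, and counting its zeros gives
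$$\deg\lambda\ge\sum_{p'}\frac1{|\Xi_N|}\sum_{(a,b)\in\Xi_N}q_{p'}(a).$$

For fixed $\tau$, the zeros of $(a,b)\mapsto\theta_{a,b}(\tau)$ form the theta divisor, which is a closed set of measure zero in $(\mathbb R/\mathbb Z)^{2h}$. So $|\Xi_N|/N^{2h}\to1$. Letting $N\to\infty$, we obtain
$$\deg\lambda\ge\sum_{p'}\int_{(\mathbb R/\mathbb Z)^h} q_{p'}(a)\,da .$$

Suppose that $p'$ lies above $p\in\Sigma$, with ramification index $e$. Then $Q_{p'}=eQ_p$, where $Q_p$ is the integral form given by the monodromy of $B$ at $p$. Its rank is $8j$ for some $j\ge1$. The integral is $e$ times the mean of $|x|^2$ over the Voronoi cell of the lattice $\mathbb Z^h/\ker Q_p$ with the form $Q_p$.

This lattice is integral, so the cell has volume at least $1$. The mean is therefore at least the mean over the centred ball of volume $1$ in $\mathbb R^{8j}$, which is
$$\frac{8j}{8j+2}\cdot\frac{((4j)!)^{1/(4j)}}{\pi}\ge\frac45\cdot\frac{24^{1/4}}\pi>0.56>\frac8{15}.$$
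Summing over the points above $\Sigma$ gives $8\deg\det\mathcal E\ge\frac8{15}d|\Sigma|$. ∎

We now finish the proof of the proposition. We have $\Omega^{rg}_Y(\log D)\subset\Omega^{rg}_Y(D)$. So, by Lemma 3.1, $\Psi$ gives a nonzero map
$$(\mathcal F^{\oplus r})^{\otimes rg}\otimes(\det\mathcal E)^{\otimes r}\longrightarrow\pi^*\big(f^*\Omega^{rg}_Y\otimes\mathcal O_C(\Sigma)\big).$$
Since $f$ is very free, the target is a direct sum of line bundles of degree less than $d|\Sigma|$.

The Hodge bundle $\mathcal E$ is nef [Ka]. By (2.2), $\mathcal F$ is nef, and so is $(\mathcal F^{\oplus r})^{\otimes rg}$. A nef bundle on a curve has no nonzero map to a line bundle of negative degree. Hence $15\deg\det\mathcal E<d|\Sigma|$, contradicting Lemma 3.2. ∎

## 4. Proof of Proposition 2.2

We use four known results. In (H1)–(H3), $S$ is a smooth connected complex variety carrying an admissible graded-polarized integral variation of mixed Hodge structure. We write $\mathbf N$ for the identity component of the Zariski closure of its monodromy group.

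**(H1)** (Deligne [D, II, §4]; Steenbrink–Zucker [SZ].) The monodromy invariants form a subvariation. In the pure case the monodromy representation is semisimple, and a local subsystem that is a Hodge substructure at one point is a subvariation. Subvariations of the first homology of an abelian scheme correspond to abelian subschemes.

**(H2)** (André [A, Theorem 1].) At a very general point of $S$, the group $\mathbf N$ is normal in the Mumford–Tate group. In particular, $\operatorname{Lie}\mathbf N$ is a mixed Hodge substructure of the endomorphisms of that fibre.

**(H3)** (Ax–Schanuel: Chiu [Ch, Theorem 1.2]; Gao–Klingler [GK].) A local lift $\Phi$ of the period map takes values in one $\mathbf N(\mathbb C)$-orbit $O$ of filtrations. Let $\mathcal Z\subset S$ be a Zariski-dense germ of a complex submanifold, and let $W$ be the Zariski closure of $\Phi(\mathcal Z)$ in $O$. Then
$$\dim S-\dim\mathcal Z\ge\dim O-\dim W.$$
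This is the cited theorem applied to the graph of $\Phi|_{\mathcal Z}$ inside $S\times W$. A Zariski-dense germ lies in no proper weakly special subvariety.

**(H4)** (Bonnet [Bo].) For an algebraic foliation on an irreducible complex variety, there is a dominant rational map $q$ with the following property. For very general $x$, the closure of the fibre of $q$ through $x$ is the Zariski closure of the leaf through $x$.

Let $\Gamma$ be the monodromy group of $H_P$ on $U$, and let $\overline\Gamma$ be its Zariski closure. The automorphisms of a fibre of $H_P$ that act trivially on $H$ and on $\mathbb Q^m$ form the vector group $\operatorname{Hom}(\mathbb Q^m,H)=H^m$.

*Step 1: $\overline\Gamma$ contains $H^m$.* This is a form of Manin's theorem of the kernel. By (H1) and (H2), $\overline\Gamma\cap H^m$ is the homology of an abelian subvariety of $A^m$. If this subvariety is proper, it is killed by some nonzero $\alpha:A^m\to A$. Put $Q=\alpha(P_1,\dots,P_m)$.

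The algebraic monodromy group of $H_Q$ then maps isomorphically onto that of $H$, so it is reductive. Hence $0\to H\to H_Q\to\mathbb Q\to0$ splits as a sequence of local systems. Since $A$ has no constant part, $H^\Gamma=0$. The invariants of $H_Q$ thus form a line, which by (H1) splits the sequence of mixed Hodge structures. So $Q$ is torsion, contrary to the independence of the $P_j$.

*Step 2: a foliation.* Let $\rho<rg$ be the maximal rank of the maps $\mu_\phi$. Let $\mathcal X$ be the open subset of the total space of $\mathcal F^{\oplus r}$ on which this rank is attained. In a local flat trivialization of $H_P$, consider the map
$$(y,\phi)\longmapsto\phi\in H_{P,\mathbb C}^{\,r}.$$
The kernel of its differential projects isomorphically onto the annihilator of $\operatorname{im}\mu_\phi$ in $T_yU$. So the map has constant rank on $\mathcal X$, and its fibres define a foliation. The foliation is algebraic because the Gauss–Manin connection is algebraic. The leaf through $(y,\phi)$ projects locally isomorphically onto the germ
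$$\mathcal Z=\{y':\phi_1,\dots,\phi_r\in\mathcal F_{y'}\}\subset U,$$
which has codimension $\rho$.

Fix a very general point $(y,\phi)\in\mathcal X$. Let $S$ be the smooth locus of the Zariski closure of $\mathcal Z$ in $U$. Let $\mathbf N$ be the connected algebraic monodromy group of $H_P|_S$, with Lie algebra $\mathfrak n$.

*Step 3: the structure of $\mathbf N$.* On a dense Zariski-open subset of $\mathcal X$, the map $q$ of (H4) is a topological fibre bundle with smooth connected fibres. This open set has monodromy group $\Gamma$, so the monodromy group of a fibre is normal in $\Gamma$. The fibre through $(y,\phi)$ dominates $S$. Hence the two have the same connected algebraic monodromy group, and $\mathbf N$ is normal in $\overline\Gamma$.

It follows that $\mathfrak n\cap H^m$ and $\mathfrak nH$ are local subsystems on all of $U$. By (H2) they are Hodge substructures at a point of $S$, so by (H1) they are subvariations. Since $A$ is simple:

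* $\mathfrak n\cap H^m=H_1(B,\mathbb Q)$ for an abelian subvariety $B\subset A^m$ isogenous to some $A^a$;
* $\mathfrak nH$ is $0$ or $H$.

If $\mathfrak nH=H$, then Step 1 and normality give $\mathfrak n\supset[\mathfrak n,H^m]=H^m$. Therefore
$$a=m\qquad\text{or}\qquad\mathfrak n=H_1(B,\mathbb Q). \tag{4.1}$$

*Step 4: Ax–Schanuel.* The images of the $\phi_i$ in $\mathbb C^m$ form an $r\times m$ matrix $c$. Consider the linear map
$$\ell:\mathfrak n_{\mathbb C}\to(H_{P,\mathbb C}/\mathcal F_y)^r=(\operatorname{Lie}A_y)^r,\qquad X\mapsto(X\phi_i)_i .$$
Its image contains the image of $\operatorname{Lie}B_y\subset(\operatorname{Lie}A_y)^m$ under $c$. Since $A$ is simple, some coordinate projection $B\to A^a$ is an isogeny. So the latter image has dimension $g\min(a,r)$ for general $c$. There are only countably many abelian subvarieties $B$, and $(y,\phi)$ is very general. Hence
$$\operatorname{rank}\ell\ge g\min(a,r).$$

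The period map of $U$ also has maximal rank at $y$. Both conditions are open. After moving $y$ slightly inside $\mathcal Z$, we may therefore assume that $y\in S$.

Take $O$ and $W$ as in (H3). The irreducible variety $W$ contains $\mathcal F_y$ and lies in $\{F\in O:\phi_1,\dots,\phi_r\in F\}$. The equations defining this locus have rank $\operatorname{rank}\ell$ at $\mathcal F_y$. So $\dim O-\dim W\ge g\min(a,r)$, and (H3) gives
$$\rho=\operatorname{codim}_US+\dim S-\dim\mathcal Z\ \ge\ \operatorname{codim}_US+g\min(a,r).$$

Since $\rho<rg$, we get $a<r\le m$. By (4.1), $\mathfrak n=H_1(B,\mathbb Q)$, and hence $\dim O=\dim B=ag$. The rank of the period map of $U$ at $y$ is therefore at most
$$\operatorname{codim}_US+ag\le\rho<rg. \qquad ∎$$

This completes the proof of Theorem E.

## 5. Proof of Theorem A

**Lemma 5.1.** *Let $L/K$ be any finite Galois extension of fields containing $k$, with group $G$. Let $A/K$ be an abelian variety of dimension $g$. Let $\Lambda\subset A(L)$ be a finitely generated $G$-stable subgroup such that $G$ acts faithfully on $\Lambda\otimes\mathbb Q$.*

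*Then there is a $G$-stable subfield $M\subset L$, finitely generated over $k$, on which $G$ acts faithfully, with*
$$\operatorname{trdeg}_kM\le\operatorname{var}(A,\Lambda)+g.$$
*Moreover, there is an abelian variety $A_0/M^G$ of dimension at most $g$ such that $G$ acts faithfully on $A_0(M)\otimes\mathbb Q$.*

*Proof.* Replace $\Lambda$ by a nonzero multiple whose Zariski closure is connected. This closure is $G$-stable, hence defined over $K$. So we may assume that $\Lambda$ is Zariski dense in $A$.

Choose a polarization over $K$ and a finite $G$-stable generating set $(P_j)$ of $\Lambda$. The polarized abelian variety with the marked points $P_j$ has no nontrivial geometric automorphisms. It therefore has a model $A_1$ over its field of moduli $M_0\subset L$, unique up to unique isomorphism. The field $M_0$ is finitely generated over $k$, of transcendence degree $\operatorname{var}(A,\Lambda)$.

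Conjugating by an element of $G$ only relabels the marked points. So $M_0$ is $G$-stable. By uniqueness, the semilinear action of $G$ on $A_L$ comes from a semilinear action on $A_1$.

Suppose that $\sigma\ne1$ acts trivially on $M_0$. Since it moves some $P_j$, it acts on $A_1$ as a nontrivial automorphism. In characteristic zero, it then acts on $\operatorname{Lie}A_1$ by a nontrivial $M_0$-linear map $T_\sigma$.

The $K$-vector space $\operatorname{Lie}A$ is Zariski dense in $\operatorname{Lie}A\otimes_KL=\operatorname{Lie}A_1\otimes_{M_0}L$. So we can choose $v\in\operatorname{Lie}A$ that is fixed by none of the maps $T_\sigma\otimes1$. Let $M$ be generated over $M_0$ by the coordinates of $v$ in a basis of $\operatorname{Lie}A_1$.

Since $v$ is $G$-invariant, $M$ is $G$-stable. If $\sigma$ acts trivially on $M$, then $(T_\sigma\otimes1)v=v$, and so $\sigma=1$. Finally, $A_1\otimes_{M_0}M$ descends to $M^G$. Take $A_0$ to be this descent. ∎

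*Proof of Theorem A.* The field $L_1=L\otimes_k\overline k$ is Galois over $K$. Consider the isotypic components of $A_{L_1}$. Let $A'$ be the sum of those whose simple factor $B$ satisfies $\operatorname{rk}B(L_1)\le14\dim B$. Let $A''$ be the sum of the others. Both are Galois stable, so they are defined over $K$, and $A$ is isogenous to $A'\times A''$. Let $G'$ and $G''$ be the kernels of the actions of $G$ on $A'(L)\otimes\mathbb Q$ and $A''(L)\otimes\mathbb Q$. Then $G'\cap G''=1$.

The space $V=A'(L)\otimes\mathbb Q$ has dimension at most $14\dim A'$. By Galois descent, $(V\otimes_{\mathbb Q} L)^G$ is Zariski dense in $V\otimes_{\mathbb Q} L$. Choose a vector in it that is fixed by none of the $L$-linear maps $\sigma\otimes1$ with $\sigma\notin G'$. Its coordinates in a basis of $V$ generate a $G$-stable field $M_1$ over $k$. The kernel of the action on $M_1$ is $G'$, and $\operatorname{trdeg}_kM_1\le14\dim A'$.

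By Theorem E, every finitely generated $\Lambda\subset A''(L)$ satisfies $\operatorname{var}(A'',\Lambda)\le15\dim A''$. Apply Lemma 5.1 to $A''$ and the extension $L^{G''}/K$. We obtain a $G$-stable field $M_2$ on which the kernel of the action is $G''$, with $\operatorname{trdeg}_kM_2\le16\dim A''$.

The group $G$ acts faithfully on $M_1M_2$, and $\operatorname{trdeg}_kM_1M_2\le16\dim A$. ∎

## 6. Proofs of Theorem B and Corollary D

**Lemma 6.1.** *Let $K'/K$ have degree $n>2g+2$, and suppose that its Galois closure $L$ has group $S_n$. If $K'/K$ is not $g$-stable, then some abelian variety over $K$ of dimension at most $g$ realizes $V(K'/K)$.*

*Proof.* Let $X$ be a torsor under $A$, with $\dim A\le g$, and let $P\in X(K')\setminus X(K)$. The conjugates $P_1,\dots,P_n$ of $P$ are not all equal. Their differences generate a nonzero subgroup $\Lambda\subset A(L)$. It is an $S_n$-equivariant quotient of the sum-zero sublattice of $\mathbb Z^n$.

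Suppose that $\Lambda$ is finite, and let $p$ be a prime dividing its order. Then $\Lambda/p\Lambda$ is a nonzero quotient of the sum-zero submodule of $\mathbb F_p^n$, and its dimension is at most $2g$. A submodule containing a vector $x$ with $x_i\ne x_j$ contains $x-(ij)x$, and hence all sum-zero vectors. So every proper submodule consists of constant vectors. This gives $n-2\le2g$, a contradiction.

Thus $\Lambda\otimes\mathbb Q$ is a nonzero quotient of the irreducible module $V(K'/K)$. ∎

Buhler and Reichstein [BR, §§3, 6] proved that
$$\operatorname{ed}_k\big(k(x_1,\dots,x_n)/k(x_1,\dots,x_n)^{S_n}\big)\ge\lfloor n/2\rfloor,$$
$$\operatorname{ed}_k\big(k(\sqrt{t_1},\dots,\sqrt{t_n})/k(t_1,\dots,t_n)\big)=n.$$
The first extension is the Galois closure of the one in Theorem B. In both cases the top field is rational over $k$, and the module in Corollary D is faithful. So Theorem A gives the lower bounds in Corollary D.

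The upper bound in (1) is Suresh's theorem. For (2), his theorem realizes any eight quadratic characters in one elliptic curve, and we take a product of $\lceil n/8\rceil$ such curves.

If the extension in Theorem B were not $g$-stable, Lemma 6.1 and Theorem A would give $\lfloor n/2\rfloor\le16g$. This contradicts $n\ge32g+2$. ∎

## 7. Proof of Theorem C

Let $L$ be the Galois closure of $K'/\mathbb C(t)$. Its group $G$ is transitive and generated by transpositions, so $G=S_n$. Let $a_1,\dots,a_b$ be the branch points.

Suppose that $K'/\mathbb C(t)$ is not $g$-stable. Apply Lemma 6.1, and then Lemma 5.1 with $k=\overline{\mathbb Q}$. We obtain a finitely generated $G$-stable field $\overline{\mathbb Q}\subset M\subset L$ with a faithful action of $G$. We also obtain an abelian variety $A_0/M^G$ of dimension at most $g$ such that $G$ acts faithfully on $A_0(M)\otimes\mathbb Q$. The group $\Lambda$ in Lemma 6.1 has $n-1$ generators, so (2.1) gives
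$$\operatorname{trdeg}_{\overline{\mathbb Q}}M\le\tfrac12g(g+1)+ng<n^2/2 .$$

Let $M'\subset M$ be the function field of the base of the maximal rationally connected fibration of a smooth projective model of $M$ [Ko, IV.5]. It is $G$-stable by uniqueness. Let $Z$ be a smooth projective model of $M'$ with a regular action of $G$, and put $u=\dim Z$. Then $u<n^2/2$, and $Z$ is not uniruled [GHS].

**Claim.** *$G$ acts trivially on $M'$.*

Suppose not. Then every transposition acts nontrivially on $Z$.

The cover and the inclusion $M\subset L$ are defined over a finitely generated subfield of $\mathbb C$. Spreading out, we obtain:

* a smooth $\overline{\mathbb Q}$-variety $B$ on which the $a_i$ are regular functions;
* a $G$-cover $\pi:\mathcal C\to\mathbb P^1\times B$, with $\mathcal C$ smooth and proper over $B$, branched along the disjoint sections $t=a_i$;
* a dominant $G$-equivariant rational map $f:\mathcal C\dashrightarrow Z$.

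Let $\mathcal N\subset\Omega^1_{\mathbb P^1\times B}$ be the saturated subsheaf generically spanned by the forms $dh$ with $h\in M'^{\,G}$. It has rank $u$. After shrinking $B$, we may assume that $f$ is a morphism and that $\mathcal N$ is a subbundle, since each of these fails only in codimension at least two. Since the $a_i$ are algebraically independent, we may also assume that $da_1,\dots,da_b$ are everywhere linearly independent.

Let $R\subset\mathcal C$ be a prime divisor above $t=a_i$. A transposition fixes $R$ pointwise, so $f(R)$ is not dense in $Z$. Choose a nonzero $h\in M'^{\,G}$ that is regular and vanishes at the generic point of the closure of $f(R)$. As a function on $\mathbb P^1\times B$, it vanishes to some order $j\ge1$ along $t=a_i$. The rational section $(t-a_i)\,dh/h$ of $\mathcal N$ has the value $j(dt-da_i)$ at the generic point of this divisor. Hence
$$dt-da_i\ \text{ lies in the fibre of }\mathcal N\text{ at every point of }t=a_i. \tag{7.1}$$

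Fix a general $z\in B$, and restrict $\mathcal N$ to $\mathbb P^1\times\{z\}$. We get
$$N=\bigoplus_{j=1}^u\mathcal O(-\delta_j)\subset\mathcal O(-2)\oplus(T_z^*B\otimes\mathcal O),\qquad\delta_j\ge0 .$$
Put $\delta=\sum_j\delta_j$. A map $\mathcal O(-\delta_j)\to T_z^*B\otimes\mathcal O$ is given by a vector-valued binary form of degree $\delta_j$. Its values therefore span a space of dimension at most $\delta_j+1$. By (7.1), the values of the projection $N\to T_z^*B\otimes\mathcal O$ include all the $da_i$. Thus
$$b\le u+\delta. \tag{7.2}$$

Let $\widetilde N$ be the saturation of $\pi^*N$ in $\Omega^1_{\mathcal C}|_{\mathcal C_z}$. On $\mathcal C_z$, the cokernel of $\pi^*\Omega^1_{\mathbb P^1\times B}\to\Omega^1_{\mathcal C}$ has length one at each of the $|G|b/2$ ramification points. So $\deg\widetilde N\le|G|(b/2-\delta)$.

The bundle $f^*\Omega^1_Z|_{\mathcal C_z}$ is a subsheaf of $\widetilde N$ of full rank. Its degree is nonnegative, since otherwise $Z$ would be covered by $K_Z$-negative curves and hence be uniruled [MM]. So $\delta\le b/2$. With (7.2) this gives $b\le2u<n^2$, a contradiction. The claim is proved.

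Now $M$ is the function field of a geometrically rationally connected variety over $M'$, and $G\subset\operatorname{Aut}_{M'}(M)$. Apply Theorem A to $A_0$, with ground field $M'$. It gives a $G$-stable intermediate field of transcendence degree at most $16g$ over $M'$ on which $G$ acts faithfully. A variety dominated by a rationally connected variety is rationally connected. So $S_n$ acts faithfully on a smooth projective rationally connected variety of dimension at most $16g$ over $\overline{M'}$.

Kollár and Zhuang [KZ, Corollary 20] proved that, in characteristic zero, a faithful action of $S_n$ on such a variety of dimension $e$ forces $n\le4e+1$. Hence $n\le64g+1$, contrary to the hypothesis. ∎

## 8. A sharper bound in genus one

Suresh [S, §7] calls a point of $M_{1,n}$ *very versal* for $H\subset S_n$ if it is the generic point of the image of an $H$-equivariant rational map from a linear representation of $H$. He asks whether such a point exists for $n\ge11$ and a transitive group $H$.

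**Proposition 8.1.** *In characteristic zero, a rationally connected subvariety of $M_{1,n}$ has dimension at most $10$. For $n\ge22$, no point of $M_{1,n}$ is very versal for $S_n$, and the extension of Theorem B is $1$-stable.*

*Proof.* Work over $\overline k$, and let $T\subset M_{1,n}$ have dimension at least $11$.

If the $j$-invariant is nonconstant on $T$, extend it to a transcendence basis using coordinates of the marked points. This shows that some forgetful map $T\to M_{1,11}$ is dominant. But $M_{1,11}$ has Kodaira dimension $0$ [BF].

If $j$ is constant, equal to $j(E)$, then $T$ similarly dominates $E^w/\operatorname{Aut}(E,0)$, where $w=|\operatorname{Aut}(E,0)|\le6$. A resolution of this quotient carries the nonzero holomorphic form $dz_1\wedge\dots\wedge dz_w$. In both cases $T$ is not rationally connected.

Now let $n\ge22$, and let $T$ be the closure of a very versal point for $S_n$. The kernel of the action of $S_n$ on $T$ is a normal subgroup realized by automorphisms of a genus one curve. It is therefore solvable, and hence trivial. By [BR], $\dim T\ge\lfloor n/2\rfloor\geq 11$, which is impossible since $T$ is unirational.

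Finally, a new point over $K'$ on a genus one curve over $K$ would, with its conjugates, define such a very versal point. ∎

Thus the least degree in which the general extension is $1$-stable lies between $11$ and $22$. We do not determine it.
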